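\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumerate,amssymb,mathtools,microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\C}{\mathbb C}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\JS}{\mathcal Z}
\newcommand*{\UHF}{\mathcal Q}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Jiang--Su algebra is a transformation group C*-algebra}
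\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jiang--Su algebra is the crossed product of a free minimal action of a countable elementary amenable group on a compact metrisable space. In particular, it is generated by an irreducible unitary representation of a discrete amenable group. The same conclusions hold for every stably finite classifiable C*-algebra whose traces are integer valued on $K_0$, and for every stably finite classifiable C*-algebra which absorbs the universal UHF algebra. In neither case is there any further restriction on the K-groups, the trace simplex or the pairing between them.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In \cite{JS} Jiang and Su constructed a simple, nuclear, infinite-dimensional C*-algebra $\JS$ with the K-theory and traces of $\C$. We call a C*-algebra \emph{classifiable} if it is unital, separable, simple, nuclear and $\JS$-stable and satisfies the UCT. Such algebras are determined by K-theory and traces. Many stably finite examples arise as crossed products $C(X)\rtimes G$ by free minimal actions of amenable groups, or as simple quotients of C*-algebras of amenable groups. This raises the problem of deciding which classifiable algebras arise in these ways. The basic case is $\JS$ itself, which to our knowledge has not been realised in either form.

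Much more is known if groups are replaced by groupoids. Deeley, Putnam and Strung \cite{DPS1} found a minimal homeomorphism of a space with the K-theory of a point, and obtained $\JS$ as an orbit-breaking \emph{subalgebra} of its crossed product. In \cite{DPS2} they realised in a similar way many projectionless algebras with prescribed K-groups. Li \cite{Li} showed that every stably finite classifiable algebra comes from a twisted \'etale groupoid. Constructions with groups have had a more limited range. Minimal homeomorphisms of the Cantor set realise all non-cyclic simple dimension groups \cite{HPS}, but always with $K_1=\Z$. Indeed, if $G$ maps onto $\Z$ and preserves a probability measure on $X$, then $K_1(C(X)\rtimes G)\neq0$ by the Pimsner--Voiculescu sequence \cite{PV}. For algebras generated by irreducible representations of nilpotent groups we refer to \cite{EG}.

In this paper we show that a stably finite classifiable algebra $A$ is isomorphic to $C(X)\rtimes G$, for a free minimal action of a countable elementary amenable group $G$ on a compact metrisable space $X$, in each of the following cases:
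\begin{enumerate}
\item Every trace of $A$ is integer valued on $K_0(A)$. Here $G$ can be chosen torsion-free and independent of $A$, and $X$ can be chosen connected.
\item $A\cong A\otimes\UHF$, where $\UHF$ denotes the universal UHF algebra.
\end{enumerate}
The first class contains $\JS$. It allows $K_0(A)=\Z[1]\oplus G_0$ and $K_1(A)=G_1$ for arbitrary countable abelian groups $G_0,G_1$, together with an arbitrary metrisable Choquet simplex of traces. The second shows that there is no rational obstruction at all. We do not decide whether every stably finite classifiable algebra is such a crossed product.

In \S\ref{sec:JS} we treat $\JS$. We start from the homeomorphism of \cite{DPS1}, but remove the unwanted $K_1$-class by enlarging the group. An iterated wreath product makes the group acyclic, by a swindle which goes back to Mather \cite{Mather}, while the action stays free and uniquely ergodic. The Baum--Connes isomorphism then computes the K-theory. In \S\ref{sec:integer} we use this system to turn inverse sequences of polyhedra into minimal actions, which gives (1).

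In the final section \S\ref{sec:rational} we prove (2). The pairing with traces is produced by rotation numbers. Rotations of a torus would also produce unwanted classes coming from cup products, so we rotate an inverse limit of free nilmanifolds instead. The remaining unwanted classes are removed by a flip.

\section{Acyclic groups and the Jiang--Su algebra}\label{sec:JS}

By a \emph{system} $(G,X)$ we mean an action of a countable amenable group $G$ on a compact metrisable space $X$. Measures are Borel probability measures, and traces are tracial states. A system is \emph{strictly ergodic} if it is minimal and has exactly one invariant measure. We call $X$ \emph{point-like} if $\C\to C(X)$ induces an isomorphism in K-theory. Point-like spaces are connected. By the K\"unneth formula and continuity of K-theory, countable products and inverse limits of sequences of point-like spaces are point-like. A group is \emph{acyclic} if its reduced integral homology vanishes. This property passes to direct sums.

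We shall use the following known results.
\begin{enumerate}
\item[{\bf(F1)}] If $(G,X)$ is free and minimal, then $C(X)\rtimes G$ is simple \cite{AS} and nuclear and satisfies the UCT \cite{Tu}. Restriction to $C(X)$ identifies its traces with the invariant measures \cite{KTT}.
\item[{\bf(F2)}] Let $G$ be countable, torsion-free and amenable. If an equivariant $*$-homomorphism $B\to B'$ of separable $G$-algebras induces an isomorphism in K-theory, then so does $B\rtimes G\to B'\rtimes G$ (see \cite{HK} together with \cite{CEO} or \cite{MN}). Tensoring with $\UHF$ gives the same statement for rational K-theory. Moreover, $K_*(C^*(G))\cong K_*(BG)$ by \cite{HK}. Hence, if $G$ is also acyclic, $\C\to C^*(G)$ induces an isomorphism in K-theory.
\item[{\bf(F3)}] A stably finite classifiable algebra $A$ is determined up to isomorphism by $(K_0(A),[1])$, $K_1(A)$, the trace simplex $T(A)$, and the pairing of $K_0(A)$ with $T(A)$. This is due to \cite{GLN,EGLN,TWW,CETWW}; see \cite{CGSTW} for this formulation. Here $T(A)$ is a non-empty metrisable Choquet simplex.
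\item[{\bf(F4)}] There is a strictly ergodic homeomorphism $\zeta$ of an infinite, finite-dimensional, point-like space $P_0$ \cite{DPS1}. Its crossed product is $\JS$-stable \cite{TW2}.
\end{enumerate}

We also need two elementary ways of combining systems.

\begin{lemma}\label{lem:product}
Let $(H,P)$ be strictly ergodic with invariant measure $m$, and let $H$ act trivially on a compact metrisable space $Y$. Then the closed invariant subsets of $Y\times P$ are the sets $Y'\times P$ with $Y'\subseteq Y$ closed, and the invariant measures are the products $\nu\times m$. Moreover, $(\bigoplus_IH,P^I)$ is strictly ergodic for every countable set $I$.
\end{lemma}

\begin{proof}
A closed invariant set which contains $(y,p)$ contains $\{y\}\times P$. If $\mu$ is invariant and $0\le f\in C(Y)$, then $g\mapsto\int f\otimes g\,d\mu$ is an invariant positive functional on $C(P)$, hence a multiple of $m$. This shows that $\mu$ is a product. The last assertion follows by induction for finite $I$, and then in general by projecting to finitely many coordinates.
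\end{proof}

In particular, suppose that $(G,X)$ is free and minimal and that $(H,P)$ is free and strictly ergodic. Then $(G\times H,X\times P)$ is free and minimal and has the same simplex of invariant measures as $(G,X)$. Its crossed product is the tensor product of the two crossed products.

Suppose next that $(G_n,X_n)$ are systems with $G_n\subseteq G_{n+1}$, and that we are given $G_n$-equivariant continuous surjections $X_{n+1}\to X_n$. Then $G=\bigcup_nG_n$ acts on $X=\varprojlim X_n$, since $X=\varprojlim_{k\ge n}X_k$ for every $n$. We call $(G,X)$ the \emph{limit system}. We have
\[
C(X)\rtimes G=\varinjlim C(X_n)\rtimes G_n,
\]
and the invariant measures on $X$ correspond to the compatible sequences of $G_n$-invariant measures on $X_n$. Freeness and strict ergodicity pass to limit systems.

\begin{theorem}\label{thm:JS}
There is a free, strictly ergodic system $(\Lambda,P)$ such that $\Lambda$ is torsion-free, acyclic and elementary amenable, $P$ is point-like, and
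\[
C(P)\rtimes\Lambda\cong\JS .
\]
\end{theorem}

\begin{proof}
Let $\Lambda_0=\Z$ act on $P_0$ by $\zeta$. This action is free, because it is minimal and $P_0$ is infinite. Suppose that we have constructed a free, strictly ergodic system $(\Lambda_n,P_n)$ with $\Lambda_n$ torsion-free and elementary amenable and $P_n$ point-like.

Let $E_n$ be the group of all sequences $(g_k)_{k\in\Z}$ in $\Lambda_n$ which are trivial for $k\ll0$ and constant for $k\gg0$. It contains $\bigoplus_\Z\Lambda_n$ as a normal subgroup with quotient $\Lambda_n$. Put
\[
\Lambda_{n+1}=E_n\rtimes\Z,\qquad P_{n+1}=P_n^{\Z}\times P_0,
\]
where the generator $v$ of $\Z$ shifts sequences to the right. The group $E_n$ acts coordinatewise on $P_n^\Z$ and trivially on $P_0$, while $v$ acts by the right shift on $P_n^\Z$ and by $\zeta$ on $P_0$. Then $\Lambda_{n+1}$ is countable, torsion-free and elementary amenable, and $P_{n+1}$ is point-like.

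An element outside $E_n$ has no fixed point in $P_0$, and a non-trivial element of $E_n$ has no fixed point in $P_n^\Z$. So the action is free. By Lemma~\ref{lem:product}, applied to $(\bigoplus_\Z\Lambda_n,P_n^\Z)$, closed invariant sets and invariant measures are determined by their images in $P_0$. These images are $\zeta$-invariant, so the action is strictly ergodic.

Embed $\Lambda_n$ in $E_n$ as the sequences supported at $0$, and map $P_{n+1}$ to the coordinate $0$ of $P_n^\Z$. Let $(\Lambda,P)$ be the limit system. It remains to prove that $\Lambda$ is acyclic and to identify the crossed product.

For $g\in\Lambda_n$ let $\psi(g)\in E_n$ have entries $g$ for $k\ge0$ and $1$ for $k<0$. Then $\psi$ is a homomorphism, $v\psi(\Lambda_n)v^{-1}$ commutes with $\Lambda_n$, and
\[
\psi(g)=g\cdot v\psi(g)v^{-1}\qquad(g\in\Lambda_n).
\]
A group in which every finitely generated subgroup admits such a pair $(\psi,v)$ is called pseudo-mitotic, or binate, and is acyclic by \cite{Var,Berrick}. Thus $\Lambda$ is acyclic.

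Let $D=C(P)\rtimes\Lambda$ and $D_n=C(P_n)\rtimes\Lambda_n$. By (F2), both maps $\C\to C^*(\Lambda)\to D$ induce isomorphisms in K-theory. By (F1), $D$ is simple and nuclear, satisfies the UCT and has a unique trace. By (F4), $D_0$, and hence each $D_n$, contains a unital copy of $\JS$. The coordinate $1$ of $P_n^\Z$ gives a second unital copy of $D_n$ in $D_{n+1}$, which commutes with the first. So $\JS$ embeds unitally into $D\cap D_n'$ for all $n$. This gives an approximately central sequence of unital embeddings of $\JS$, and $D$ is $\JS$-stable by \cite[Theorem~2.2]{TW1}. Now $D\cong\JS$ by (F3).
\end{proof}

\begin{corollary}\label{cor:stabilise}
For every system $(G,X)$ we have
\[
(C(X)\rtimes G)\otimes\JS\cong C(X\times P)\rtimes(G\times\Lambda).
\]
Thus the class of crossed products of free minimal systems is closed under tensoring with $\JS$.
\end{corollary}

We keep $(\Lambda,P)$ fixed from now on, together with a function $u$ as in the next lemma.

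\begin{lemma}\label{lem:u}
There is a continuous surjection $u\colon P\to[0,1]$ which carries the invariant measure to Lebesgue measure.
\end{lemma}

\begin{proof}
The map $P\to P_1\to P_0^\Z$ carries the invariant measure to a product measure. Choose a non-constant $h_0\in C(P_0,\R)$. The functions $h_0(p_k)$ are independent and identically distributed, and they are not almost surely constant. By L\'evy's theorem, a convergent sum of independent random variables has an atom only if the product of the masses of their largest atoms is positive. Hence the continuous function $\sum_{k\ge1}2^{-k}h_0(p_k)$ has a continuous distribution function. Composing the two gives $u$. The image of $u$ is closed and has full measure, so $u$ is onto.
\end{proof}

\section{Prescribing K-groups and traces}\label{sec:integer}

We want to modify the connecting maps of an inverse sequence of polyhedra, within their homotopy classes, so as to obtain minimality and prescribed invariant measures. This is the role which eigenvalue patterns play for inductive limits of subhomogeneous algebras, as in \cite{JS}. Here the parameter of the homotopy will be the function $u$.

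Let $W$ be a finite connected polyhedron with base point $w_0$, let $\Delta$ be a finite-dimensional simplex, and put $Y=W\times\Delta$. We write points of $\Delta$ as convex combinations $x=\sum_vx_vv$ of the vertices and define
\[
\iota\colon\Delta\to\Prob(Y),\qquad\iota(x)=\sum_vx_v\delta_{(w_0,v)}.
\]
The \emph{law} of a path $[0,1]\to Y$ is the image of Lebesgue measure under it. Norms of measures are total variation norms.

\begin{lemma}\label{lem:homotopy}
For every $\eps>0$ there is a continuous map $F\colon Y\times[0,1]\to Y$ with $F(\cdot,0)=\id$ such that, for every $y=(w,x)\in Y$, the path $F(y,\cdot)$ is onto $Y$ and its law is within $\eps$ of $\iota(x)$.
\end{lemma}

\begin{proof}
Let $d=\dim W$. Choose $N>d$ and $0<\delta<1$ with $4\delta+2d/N\le\eps$. By Ostrand's theorem \cite{Ostrand} there are open sets $U_1,\dots,U_N\subseteq W$, each a disjoint union of open sets of arbitrarily small diameter, such that every point lies in at least $N-d$ of them. By compactness there are continuous functions $\chi_i\colon W\to[0,1]$ with $\supp\chi_i\subseteq U_i$ such that, at every point, at least $N-d$ of them are equal to $1$.

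Since $W$ is locally contractible and path connected, the inclusions $\supp\chi_i\to W$ are null-homotopic if the diameters are small enough. Borsuk's homotopy extension theorem then gives maps $f_i\colon W\to W$ which are homotopic to the identity and equal to $w_0$ on $\supp\chi_i$. Fix a vertex $v_0$ of $\Delta$ and put
\[
y_0=(w_0,v_0),\qquad g_i(w,x)=(f_i(w),v_0).
\]
Each $g_i$ is homotopic to $\id_Y$.

Choose a path which starts at $y_0$ and fills $Y$. For each vertex $v$, fix a time at which it visits $(w_0,v)$. Given $x\in\Delta$, run through this path in total time $\delta$, inserting a pause of length $(1-\delta)x_v$ at the chosen visit to $(w_0,v)$. We obtain surjective paths $\ell_x\colon[0,1]\to Y$ starting at $y_0$, such that $\ell_x(r)$ is continuous in $(x,r)$ and the law of $\ell_x$ is within $2\delta$ of $\iota(x)$. Define
\[
L_i((w,x),r)=
\begin{cases}
\ell_x\big(\chi_i(w)(1-|2r-1|)\big)&\text{if }w\in\supp\chi_i,\\
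g_i(w,x)&\text{if }\chi_i(w)=0.
\end{cases}
\]
Both formulas give $y_0$ where both apply. So $L_i$ is a continuous homotopy from $g_i$ to itself. If $\chi_i(w)=1$, then $L_i((w,x),\cdot)$ is onto and has the same law as $\ell_x$.

Let $F$ run through $L_1,\dots,L_N$, spending time $(1-\delta)/N$ on each. Use the remaining time $\delta$ for homotopies from $\id$ to $g_1$ and from $g_i$ to $g_{i+1}$. For a given $y=(w,x)$, the stages with $\chi_i(w)=1$ take up all but at most $\delta+d/N$ of the time. Hence $F(y,\cdot)$ is onto, and its law is within $2(\delta+d/N)+2\delta\le\eps$ of $\iota(x)$.
\end{proof}

\begin{proposition}\label{prop:realise}
Let $W$ be a compact connected metrisable space and let $T$ be a non-empty metrisable Choquet simplex. Then $G=\bigoplus_\N\Lambda$ acts freely and minimally on a compact connected metrisable space $X$ such that:
\begin{enumerate}
\item the simplex of invariant measures is affinely homeomorphic to $T$;
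\item there are unit-preserving isomorphisms $K^*(X)\cong K^*(W)\cong K_*(C(X)\rtimes G)$;
\item every trace of $C(X)\rtimes G$ induces the rank homomorphism $K^0(W)\to\Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $W=\varprojlim(W_n,\varphi_n)$ with finite connected polyhedra $W_n$. By \cite{LL} we can write $T=\varprojlim(\Delta_n,\pi_n)$ with finite-dimensional simplices $\Delta_n$ and affine maps $\pi_n$. Put $Y_n=W_n\times\Delta_n$, and let $\iota_n$ and $F_n$ be as in Lemma~\ref{lem:homotopy} with $\eps=2^{-n}$.

Let $\Lambda^n$ act on $X_n=Y_n\times P^n$ through the second factor. Define $X_{n+1}\to X_n$ by
\begin{equation}\label{eq:connecting}
(y,p_1,\dots,p_{n+1})\mapsto\big(F_n((\varphi_n\times\pi_n)(y),u(p_{n+1})),p_1,\dots,p_n\big).
\end{equation}
This map is $\Lambda^n$-equivariant, and it carries every set $\{y\}\times P^{n+1}$ onto $X_n$. Let $(G,X)$ be the limit system. The action is free and $X$ is connected. The image in $X_{n+1}$ of a non-empty closed invariant set contains some $\{y\}\times P^{n+1}$, so its image in $X_n$ is all of $X_n$. Hence the action is minimal.

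Replacing $u$ by $ru$ in \eqref{eq:connecting}, for $r\in[0,1]$, gives an equivariant homotopy to the map
\[
(y,p_1,\dots,p_{n+1})\mapsto((\varphi_n\times\pi_n)(y),p_1,\dots,p_n).
\]
The inclusions of $C(W_n)$ in $C(X_n)$ and in $C(X_n)\rtimes\Lambda^n\cong C(Y_n)\otimes\JS^{\otimes n}$ induce isomorphisms in K-theory. Under these isomorphisms the connecting maps therefore become $\varphi_n^*$, which proves (2). Every class in $K_0$ comes from some $C(W_n)$, and $W_n$ is connected. This proves (3).

For (1), Lemma~\ref{lem:product} identifies the invariant measures on $X_n$ with $\Prob(Y_n)$. So the invariant measures on $X$ form the inverse limit of the maps $\kappa_n\colon\Prob(Y_{n+1})\to\Prob(Y_n)$ induced by \eqref{eq:connecting}. Let $b_n\colon\Prob(Y_n)\to\Delta_n$ send a measure to the barycentre of its image in $\Delta_n$. Then $b_n\iota_n=\id$, and Lemmas~\ref{lem:u} and~\ref{lem:homotopy} give
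\begin{equation}\label{eq:intertwine}
\|\kappa_n\nu-\iota_n\pi_nb_{n+1}\nu\|\le2^{-n}\qquad(\nu\in\Prob(Y_{n+1})).
\end{equation}
Give $\Delta_n$ the $\ell^1$-metric in barycentric coordinates. All of the maps $\kappa_n,\pi_n,\iota_n,b_n$ are affine and contractive, and they are continuous for the weak* topologies.

Write $\kappa_{n,k}$ and $\pi_{n,k}$ for the composite maps from level $k$ to level $n$. For compatible sequences $\nu=(\nu_k)$ and $x=(x_k)$ put
\[
\Phi(\nu)_n=\lim_k\pi_{n,k}b_k\nu_k,\qquad
\Psi(x)_n=\lim_k\kappa_{n,k}\iota_kx_k.
\]
By \eqref{eq:intertwine}, the terms with indices $k$ and $k+1$ differ by at most $2^{-k}$. So the limits are uniform and define continuous affine maps between the two inverse limits. Moreover, each of
\[
\|\Phi(\nu)_k-b_k\nu_k\|,\qquad\|\Psi(x)_k-\iota_kx_k\|,\qquad\|\nu_k-\iota_kb_k\nu_k\|
\]
is at most $2^{1-k}$. It follows that $\Phi$ and $\Psi$ are mutually inverse.
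\end{proof}

\begin{theorem}\label{thm:integer}
Let $A$ be a stably finite classifiable C*-algebra all of whose traces are integer valued on $K_0(A)$. Then $A\cong C(X)\rtimes\bigoplus_\N\Lambda$ for a free minimal action on a compact connected metrisable space $X$.
\end{theorem}

\begin{proof}
Since $T(A)$ is connected, all traces induce the same homomorphism $K_0(A)\to\Z$. If $G_0$ is its kernel, then $K_0(A)=\Z[1]\oplus G_0$. Every pair of countable abelian groups is the K-theory of a separable commutative C*-algebra (see \cite[\S23.10]{Bla}). So there is a second countable locally compact space $W'$ with $K^0(W')\cong G_0$ and $K^1(W')\cong K_1(A)$.

Let $W$ be the one-point compactification of $\R^2\times W'$. It is connected, and we apply Proposition~\ref{prop:realise} to $W$ and $T(A)$. The resulting crossed product has the same invariant as $A$. Taking the product with $(\Lambda,P)$ changes neither the invariant nor the isomorphism class of the group, and makes the crossed product $\JS$-stable. The result follows from (F1) and (F3).
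\end{proof}

\section{Nilrotations and arbitrary pairings}\label{sec:rational}

Recall that $\UHF$ is the crossed product of the free, strictly ergodic system
\begin{equation}\label{eq:UHF}
\Big(\bigoplus_{n\ge2}\Z/n,\ \prod_{n\ge2}\Z/n\Big).
\end{equation}
In this section we fix a stably finite classifiable algebra $A\cong A\otimes\UHF$. Its K-groups are rational vector spaces. Choose a basis $\{[1]\}\sqcup S_0$ of $K_0(A)$ and a basis $S_1$ of $K_1(A)$. Put $S=S_0\sqcup S_1$ and
\[
\eps(s)=-1\quad(s\in S_0),\qquad\eps(s)=1\quad(s\in S_1).
\]
Until the proof of Theorem~\ref{thm:rational} we assume that $S\ne\emptyset$. We shall construct a skew product, and we begin with its base and its fibre.

Let $(G_T,X_T)$ be given by Proposition~\ref{prop:realise} for a one-point space $W$ and $T=T(A)$. Put
\[
H=G_T\times\bigoplus_{\Z\setminus\{0\}}\Lambda,\qquad\Xi=X_T\times P^{\Z\setminus\{0\}}.
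\]
Then $H$ is torsion-free, acyclic and elementary amenable, $\Xi$ is point-like, and $(H,\Xi)$ is free and minimal. By Lemma~\ref{lem:product}, its invariant measures are the products $\mu_\tau$ of the invariant measures on $X_T$, indexed by $\tau\in T(A)$, with the invariant measure on each copy of $P$. We denote the coordinates in these copies by $p_n$. The reflection $n\mapsto-n$ defines compatible involutions $\sigma$ of $H$ and $\Xi$, and $\sigma$ preserves every $\mu_\tau$.

Let $J=H\times S$. For a finite set $E\subseteq J$ and $k\ge1$, let $\Gamma_{E,k}$ be the free nilpotent group of class $k$ on generators $a_j$, $j\in E$. Let $N_{E,k}$ be its real Malcev completion and let $V_{E,k}=N_{E,k}/\Gamma_{E,k}$. Lowering $k$ and sending omitted generators to $1$ gives inverse systems, and we put
\[
N=\varprojlim N_{E,k},\qquad V=\varprojlim V_{E,k}.
\]
The group $N$ acts by left translations on the compact metrisable space $V$. It preserves the limit $m_V$ of the Haar measures on the $V_{E,k}$.

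Write $e_j=\log a_j$. For every family $(r_j)\in\R^J$ the element $\exp(\sum_jr_je_j)\in N$ is well defined, since the sum is finite at each level. Abelianisation gives functions $z_j\colon V\to\T$, and translation by this element multiplies $z_j$ by $e^{2\pi ir_j}$. We abbreviate $z_{(1,s)}$ to $z_s$. The formulas
\[
h\cdot a_{(g,s)}=a_{(hg,s)},\qquad\sigma(a_{(g,s)})=a_{(\sigma(g),s)}^{\eps(s)}
\]
define an action of $H\rtimes\langle\sigma\rangle$ on $N$ by automorphisms, and a compatible action on $V$ which preserves $m_V$.

We call a family $f=(f_s)_{s\in S}$ in $C(\Xi,\R)$ \emph{admissible} if
\begin{equation}\label{eq:admissible}
f_s\circ\sigma=-\eps(s)f_s\quad(s\in S),\qquad
\int f_s\,d\mu_\tau=\tau(s)\quad(s\in S_0,\ \tau\in T(A)).
\end{equation}
For a finitely supported function $m\colon J\to\Z$ we put
\[
\theta_m^f(\xi)=\sum_{(g,s)\in J}m(g,s)f_s(g^{-1}\xi).
\]

\begin{lemma}\label{lem:generic}
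There is an admissible family $f$ such that $\mu_\tau\{\theta_m^f\in\Z\}=0$ for all $m\neq0$ and all $\tau\in T(A)$.
\end{lemma}

\begin{proof}
We first check that admissible families exist. Integration maps $C(X_T,\R)$ to the continuous affine functions on $T(A)$. Its range contains the constants and separates points, so it is dense. Averaging a function over F{\o}lner sets does not change its image, and the norms of the averages converge to the norm of the image. So the range is also closed. We may therefore choose $f_s\in C(X_T,\R)$ with the required integrals for $s\in S_0$, and $f_s=0$ for $s\in S_1$.

The admissible families thus form a non-empty closed subset of the Fr\'echet space $C(\Xi,\R)^S$. By Baire's theorem it suffices to show that, for $m\ne0$ and $\eta>0$, the set
\[
O_{m,\eta}=\big\{f\text{ admissible}:\mu_\tau\{\theta_m^f\in\Z\}<\eta\text{ for all }\tau\big\}
\]
is open and dense in this subset.

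Suppose that $f^k\to f$ and that $\mu_{\tau_k}\{\theta_m^{f^k}\in\Z\}\ge\eta$ for all $k$. We may assume that $\tau_k\to\tau$. For every $\delta>0$ the closed set $\{\dist(\theta_m^f,\Z)\le\delta\}$ has $\mu_{\tau_k}$-measure at least $\eta$ for large $k$. Hence it has $\mu_\tau$-measure at least $\eta$. Letting $\delta\to0$ gives $f\notin O_{m,\eta}$. So $O_{m,\eta}$ is open.

For density, fix $s$ with $m(\cdot,s)\ne0$. Since $H$ acts freely, for each $\xi$ there is $b\in C(\Xi,\R)$ with $\sum_gm(g,s)b(g^{-1}\xi)\ne0$. By compactness we find $b_1,\dots,b_l$, each depending on only finitely many of the $p_n$, such that the functions
\[
B_i(\xi)=\sum_gm(g,s)b_i(g^{-1}\xi)
\]
have no common zero. Choose $n_0$ so large that the $b_i$ do not depend on the coordinates $p_n$ with $|n|>n_0$, and that all $g$ occurring in the support of $m$ act trivially on these coordinates.

Integrating out these coordinates preserves admissibility, and it approximates any given family as $n_0\to\infty$. So it is enough to approximate an admissible $f$ which does not depend on them. Put
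\[
q=\sum_{i=1}^lb_i\cdot\big(u(p_{n_0+i})-\tfrac12\big),
\]
and obtain $f'$ from $f$ by adding $\delta(q-\eps(s)\,q\circ\sigma)$ to $f_s$, where $\delta>0$. Since $\int q\,d\mu_\tau=0$ for all $\tau$, the family $f'$ is admissible. We have
\[
\theta_m^{f'}=\delta\sum_{i=1}^lB_i\cdot u(p_{n_0+i})+R,
\]
where neither $R$ nor any $B_i$ depends on $p_{n_0+1},\dots,p_{n_0+l}$. If all other coordinates are fixed, this is a constant plus a non-trivial linear combination of independent uniformly distributed variables. By Fubini's theorem, $\mu_\tau\{\theta_m^{f'}\in\Z\}=0$ for all $\tau$. Since $\delta$ was arbitrary, $O_{m,\eta}$ is dense.
\end{proof}

Fix $f$ as in the lemma. On $Y=\Xi\times V$ define a homeomorphism $t$ by
\[
t(\xi,v)=(\xi,c(\xi)v),\qquad c(\xi)=\exp\Big(\sum_{(g,s)\in J}f_s(g^{-1}\xi)e_{(g,s)}\Big).
\]
We have $c(h\xi)=h\cdot c(\xi)$ for $h\in H$. The first condition in \eqref{eq:admissible} gives $\sigma(c(\xi))=c(\sigma\xi)^{-1}$. So $t$ commutes with the diagonal action of $H$, and $\sigma t\sigma=t^{-1}$. We obtain a system $(H\times\Z,Y)$ which is normalised by $\sigma$.

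\begin{lemma}\label{lem:dynamics}
The system $(H\times\Z,Y)$ is free and minimal. Its invariant measures are the measures $\mu_\tau\times m_V$ with $\tau\in T(A)$, and they are $\sigma$-invariant.
\end{lemma}

\begin{proof}
Call $\xi$ \emph{good} if $\theta_m^f(\xi)\notin\Z$ for all $m\ne0$. The good points have full measure for every $\mu_\tau$. In particular they are dense.

A translation of $V_{E,k}$ is strictly ergodic as soon as the induced rotation of the abelianised torus $\T^E$ is ergodic \cite{AGH,Parry}. For good $\xi$ this applies to $c(\xi)$ at every level. So translation by $c(\xi)$ is strictly ergodic on $V$.

An invariant measure on $Y$ projects to some $\mu_\tau$. Since $t$ acts trivially on $\Xi$, almost all of its conditional measures are invariant under $c(\xi)$, and hence equal to $m_V$. Conversely, $\mu_\tau\times m_V$ is invariant under $H$, $t$ and $\sigma$. A non-empty closed invariant set projects onto $\Xi$. It therefore contains the fibre over every good point, and so it is all of $Y$.

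Elements outside $\{1\}\times\Z$ have no fixed points in $\Xi$. For $k\ne0$ the fixed-point set of the central element $t^k$ is closed and invariant. It is not all of $Y$, since $t$ is minimal on some fibre and $V$ is infinite. So it is empty.
\end{proof}

Let $D=C(Y)\rtimes(H\times\Z)$, and let $U\in D$ be the unitary which implements $t$. We identify $T(D)$ with $T(A)$ by Lemma~\ref{lem:dynamics}, and we also write $\sigma$ for the induced automorphism of $D$.

\begin{proposition}\label{prop:K}
The space $K_1(D)\otimes\Q$ has a basis consisting of $[U]$ and the classes $[z_s]$, $s\in S$. The space $K_0(D)\otimes\Q$ has a basis consisting of $[1]$ and classes $\beta_s$, $s\in S$. These satisfy
\[
\sigma_*[U]=-[U],\quad\sigma_*[z_s]=\eps(s)[z_s],\quad
\sigma_*\beta_s=-\eps(s)\beta_s,\quad\tau(\beta_s)=\int f_s\,d\mu_\tau.
\]
\end{proposition}

\begin{proof}
By Nomizu's theorem \cite{Nomizu}, $H^*(V_{E,k};\R)$ is the cohomology of the free nilpotent Lie algebra of class $k$ on $E$. Its cochain complex is graded by total bracket length. In lengths at most $k$ it agrees with the complex of the free Lie algebra, which has no cohomology above degree one. Hence $\varinjlim_kH^*(V_{E,k};\Q)$ has a basis consisting of $1$ and the classes of the $z_j$, $j\in E$.

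Let $R\subseteq V$ be the union of the circles obtained by applying $\exp(\R e_j)$ to the base point, for $j\in J$. This is a closed $H$-invariant set, homeomorphic to the one-point compactification of $J\times(0,1)$. The preceding paragraph, the Chern character at each finite level, and continuity show that $C(V)\to C(R)$ is an isomorphism in rational K-theory. Since $\Xi$ is point-like, $C(V)\to C(Y)$ is an isomorphism in K-theory. By (F2), the algebras $B=C(Y)\rtimes H$ and $C(R)\rtimes H$ therefore have the same rational K-theory.

The group $H$ acts on $J=H\times S$ by translation. So evaluation at the base point gives a split extension
\[
0\to C_0(S\times(0,1))\otimes\mathcal K(\ell^2H)\to C(R)\rtimes H\to C^*(H)\to0.
\]
Using (F2) again, we find that $K_0(B)\otimes\Q=\Q[1]$ and that the classes $[z_s]$ form a basis of $K_1(B)\otimes\Q$.

Scaling $f$ gives an $H$-equivariant isotopy from $t$ to the identity. So the Pimsner--Voiculescu sequence for $D=B\rtimes\Z$ breaks into short exact sequences
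\begin{equation}\label{eq:PV}
0\to K_i(B)\to K_i(D)\xrightarrow{\ \partial\ }K_{1-i}(B)\to0.
\end{equation}
Since $\partial[U]=\pm[1]$, we obtain the asserted basis of $K_1(D)\otimes\Q$. The formulas for $\sigma_*$ on this basis follow from $\sigma(U)=U^*$ and $\sigma(z_s)=z_s^{\eps(s)}$.

Fix $s$, and choose a compact symmetric interval $I$ containing $f_s(\Xi)$. Let $\Z$ act on $I\times\T$ by $(\theta,z)\mapsto(\theta,e^{2\pi i\theta}z)$. The crossed product $\mathcal A_I$ is the continuous field of rotation algebras over $I$. By the Pimsner--Voiculescu sequence and the five lemma, evaluation at $\theta=0$ gives $K_0(\mathcal A_I)\cong K^0(\T^2)$. Let $\beta$ correspond to the Bott class of rank zero, so that $\partial\beta=\pm[z]$.

The canonical trace of the fibre at $\theta$ takes a value on $\beta$ which depends continuously on $\theta$ and vanishes at $0$. With a suitable choice of sign for $\beta$, this value is congruent to $\theta$ modulo $\Z$ (see \cite{PV,Elliott}). It is therefore equal to $\theta$.

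The $\Z$-equivariant map $(f_s,z_s)\colon Y\to I\times\T$ induces a unital homomorphism $\mathcal A_I\to D$. Let $\beta_s$ be the image of $\beta$. Then $\partial\beta_s=\pm[z_s]$, so \eqref{eq:PV} gives the asserted basis of $K_0(D)\otimes\Q$. The image of $\mu_\tau\times m_V$ in $I\times\T$ is the product of $(f_s)_*\mu_\tau$ with Haar measure. Hence $\tau(\beta_s)=\int f_s\,d\mu_\tau$.

Finally, $\sigma$ corresponds to the automorphism of $\mathcal A_I$ given by
\[
\theta\mapsto-\eps(s)\theta,\qquad z\mapsto z^{\eps(s)},\qquad U\mapsto U^*.
\]
At $\theta=0$ it is induced by a map of $\T^2$ of degree $-\eps(s)$. So $\sigma_*\beta_s=-\eps(s)\beta_s$.
\end{proof}

By Proposition~\ref{prop:K} and \eqref{eq:admissible}, the assignments $[1]\mapsto[1]$, $s\mapsto\beta_s$ for $s\in S_0$, and $s\mapsto[z_s]$ for $s\in S_1$ define an isomorphism
\begin{equation}\label{eq:invariants}
K_*(A)\cong\big(K_*(D)\otimes\Q\big)^{\sigma_*}
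\end{equation}
which preserves the unit and the pairing with traces. To pass to the fixed part we use a dynamical form of the model action of $\Z/2$ with the Rokhlin property (compare \cite{Izumi}).

\begin{theorem}\label{thm:rational}
Every stably finite classifiable C*-algebra $A$ with $A\cong A\otimes\UHF$ is the crossed product of a free minimal action of a countable elementary amenable group on a compact metrisable space.
\end{theorem}

\begin{proof}
If $S=\emptyset$, the product of $(G_T,X_T)$ with the system \eqref{eq:UHF} has crossed product $A$, by (F1) and (F3). So assume that $S\ne\emptyset$.

Let $\Omega=(\Z/2)^\N$, and let $L\subseteq\Omega$ be the subgroup of eventually constant sequences. An element of $L$ acts on $\Omega$ by translation. On $Y$ and on $H\times\Z$ we let it act by $\sigma$ if its limit is $1$, and trivially if its limit is $0$. This gives an action of the elementary amenable group $G=(H\times\Z)\rtimes L$ on $X=Y\times\Omega$.

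Elements with non-trivial $L$-component have no fixed points in $\Omega$, so the action is free by Lemma~\ref{lem:dynamics}. The finitely supported sequences act trivially on $Y$ and strictly ergodically on $\Omega$. By Lemmas~\ref{lem:product} and~\ref{lem:dynamics}, the action is minimal, and its invariant measures are the products of the measures $\mu_\tau\times m_V$ with Haar measure on $\Omega$.

Let $L_n\subseteq L$ consist of the sequences which are constant from the $n$-th term on. It maps isomorphically onto the quotient $\Omega_n=(\Z/2)^n$ of $\Omega$. Thus
\[
C(X)\rtimes G=(D\otimes C(\Omega))\rtimes L=\varinjlim\,(D\otimes C(\Omega_n))\rtimes L_n,
\]
and the $n$-th algebra is isomorphic to $M_{2^n}(D)$. We identify its K-theory with $K_*(D)$ through the corner $D\otimes\delta_0$.

At the next stage $d\otimes\delta_0$ becomes $d\otimes\delta_0+d\otimes\delta_{(0,\dots,0,1)}$. The element $(0,\dots,0,1,1,\dots)$ of $L_{n+1}$ conjugates the second summand to $\sigma(d)\otimes\delta_0$. So the connecting maps in K-theory are $1+\sigma_*$. Sending a class $x$ at stage $n$ to $2^{-n-1}(x+\sigma_*x)$ therefore gives an isomorphism
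\[
K_*(C(X)\rtimes G)\otimes\Q\cong\big(K_*(D)\otimes\Q\big)^{\sigma_*}.
\]
It preserves the unit. It also preserves the pairing with traces, since a class $x$ at stage $n$ has trace $2^{-n}\tau(x)$ and every $\tau$ is $\sigma$-invariant.

Now take the product of $(G,X)$ with the system \eqref{eq:UHF}. Its crossed product $(C(X)\rtimes G)\otimes\UHF$ is $\JS$-stable, hence classifiable by (F1). By \eqref{eq:invariants} it has the same invariant as $A$, and (F3) completes the proof.
\end{proof}

\begin{corollary}\label{cor:reps}
Let $A$ be as in Theorem~\ref{thm:integer} or Theorem~\ref{thm:rational}. Then $A$ is isomorphic to the C*-algebra generated by an irreducible unitary representation of a countable elementary amenable group. In particular, this holds for $\JS$, and for $B\otimes\UHF$ whenever $B$ is stably finite and classifiable.
\end{corollary}

\begin{proof}
Write $A=C(X)\rtimes G$ as in these theorems. Choose a countable $G$-invariant subgroup $M\subseteq C(X,\T)$ which generates $C(X)$. Then $M\rtimes G$ is elementary amenable, and it generates $A$ as a group of unitaries. Any irreducible representation of $A$ is faithful, because $A$ is simple, and it restricts to an irreducible representation of $M\rtimes G$.
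\end{proof}

\begin{remark}
Absorption of $\UHF$ is used in three places in this section: to choose bases of the K-groups, to compute the K-theory of $V$ from its cohomology, and to split off the part fixed by $\sigma$. Our arguments therefore leave open the realisation of an arbitrary integral pairing, for example for projectionless algebras whose traces do not all agree on $K_0$.
\end{remark}

\end{document}
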